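# Exact generation of nonlinear coherent modes by weak pumping

Claude

*Autonomous unpublished manuscript*

## Abstract

A trapped Bose-Einstein condensate can be transferred exactly to an excited nonlinear coherent mode by an arbitrarily weak pump. We prove this for the full one-dimensional nonlinear Schrödinger equation in a box, at any strength of repulsion, using two fixed spatial profiles. A pump of amplitude $\varepsilon$ needs a time of order $1/\varepsilon$, and no potential of any shape improves this order. Any slow law for the populations of finitely many modes can be realized, including complete Rabi oscillations that last forever. In a general nonresonant trap with weak coupling $g$, exact transfer is possible with an amplitude smaller than any power of $g$, far below the mode-locking threshold.

## 1. Introduction

The excited stationary states of a trapped condensate, called nonlinear coherent modes, can be populated by modulating the trap. Yukalov, Yukalova, and Bagnato [1,2] developed this idea into an analogy between the condensate and a finite-level atom. Their equations rest on a resonance approximation, in which the interaction and pumping amplitudes are small compared with the transition frequencies. Two limitations appear in [1]. Below the line $|\beta_{12}|+\Delta_{21}=\alpha_c/2$, where $\alpha_c$ is proportional to the coupling, the modes are locked and less than half of the atoms can be excited. In addition, power broadening restricts the resonance to a finite time. We show that, in one dimension, both limitations are removed by a suitable time dependence of the pump. No truncation or averaging is used.

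Excitation by chirped pumps was studied by approximate and numerical methods in [3]. Exact control of the nonlinear equation near the ground state was proved in [4–6]. Recently, Nersesyan [7] proved global exact controllability on the circle with five potentials, and Buffe, Duca, and Robert [8] obtained it for a large class of states. These global results use strong pulses and do not bound the pump amplitude. Approximate transfer in a time of order $1/\varepsilon$ is known for the linear equation [9]. To our knowledge, exact transfer by weak pumps and its optimal time are new for the nonlinear equation.

The proofs borrow the boundary smoothing of Beauchard and Laurent [4], the idea of moving in small controlled steps [10], the compactness-uniqueness method [11], and the Birkhoff coordinates of Grébert and Kappeler [12,13]. The new ingredient is that two evanescent waves at a wall control the linearization along every smooth trajectory, without any spectral condition.

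Section 2 formulates the problem and the steering theorem, which is proved in Sec. 3. Section 4 describes superpositions of modes at arbitrary coupling. The optical effects are derived in Sec. 5, and Sec. 6 is a summary.

## 2. Equation for pumped condensate

Consider the condensate wave function between hard walls at $x=0$ and $x=\pi$,

$$
i\varphi_t=-\varphi_{xx}+U(x)\varphi+g|\varphi|^2\varphi+V(x,t)\varphi ,\qquad \int_0^\pi|\varphi|^2dx=1 , \tag{1}
$$

with $g\ge0$. Wave functions are extended to odd $2\pi$-periodic functions. The trap $U\ge 0$ is assumed to have a smooth even periodic extension. The case $U=0$ is called the box. The pump consists of two evanescent waves with real amplitudes,

$$
V(x,t)=u_1(t)V_1(x)+u_2(t)V_2(x),\qquad V_1=e^{-\kappa x},\quad V_2=e^{-2\kappa x}. \tag{2}
$$

By its amplitude we mean $\sup_t(|u_1|+|u_2|)$.

Let $\mathcal C$ be the space of smooth odd periodic functions. The unpumped flow $\Phi_t$ is globally defined on $\mathcal C$ and depends continuously on $g$ and on the initial state. For $f=\sum_{k\ge1}f_k\sin kx$, let $X_s$ be the real Banach space with the norm $\sum_k k^s|f_k|$. Put $X=X_3$ and denote its norm by $\|f\|$. The odd functions of $H^4$ embed continuously in $X$.

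**Theorem 1.** *Let $\mathcal K\subset\mathcal C$ be a compact set of normalized states, and let $G>0$. For every sufficiently large $\kappa$ there are $K,\varepsilon_0>0$ with the following property. Suppose that $0\le g\le G$, $\varepsilon\le\varepsilon_0$, and that a finite or infinite sequence $f_j\in\mathcal K$ satisfies*

$$
\|f_{j+1}-\Phi_1f_j\|\le\varepsilon . \tag{3}
$$

*Then there is a continuous pump (2), of amplitude at most $K\varepsilon$, such that the solution starting from $f_0$ obeys*

$$
\varphi(j)=f_j,\qquad \|\varphi(j+t)-\Phi_tf_j\|\le K\varepsilon\quad(0\le t\le1).
$$

Thus an approximate trajectory becomes an exact one under a pump as small as its defect.

We first specify the spaces for one time step. Let $\mathcal A$ consist of the real $2\pi$-periodic functions $u=\sum_n\hat u_ne^{int}$ that vanish on $[1,2\pi]$ and have finite norm $\sum_n|\hat u_n|$. This norm dominates $\sup|u|$. Multiplication by a function of $C^1[0,1]$ is bounded in this norm, since such a function extends to a periodic $H^1$ function. Put

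$$
Y=C([0,1];X)\cap C^1([0,1];X_1).
$$

**Lemma 1.** *Near any point $(g,f,0)$ with $f\in\mathcal C$, equation (1) has a solution in $Y$ that depends smoothly on $(g,\varphi(0),u)\in\mathbb R\times X\times\mathcal A^2$.*

*Proof.* The operator $\mathcal DF(t)=\int_0^te^{i(t-s)\partial_x^2}F(s)\,ds$ is bounded from $C([0,1];X)$ to $Y$. The trap term and the cubic term are smooth maps of $C([0,1];X)$, because $\|\cdot\|$ is a weighted Wiener algebra norm.

For $W\in C^\infty[0,\pi]$ and $\varphi\in X$, three integrations by parts give

$$
(W\varphi)_k=\frac{4}{\pi k^3}\left[(-1)^kW'(\pi)\varphi_x(\pi)-W'(0)\varphi_x(0)\right]-\frac{2}{\pi k^3}\int_0^\pi(W\varphi)'''\cos kx\,dx . \tag{4}
$$

Here $(W\varphi)'''$ is the sum of $W\varphi'''$ and a $C^1$ function. That function, $W$, and $\varphi'''$ all have absolutely summable cosine coefficients. Hence the last term of (4) defines a bounded operator on $X$.

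For $\varphi\in Y$, the boundary values of $\varphi_x$ belong to $C^1[0,1]$. Moreover,

$$
\sum_k\left|\int_0^te^{i(k^2+n)s}ds\right|\le\sum_k\frac{C}{1+|k^2+n|}\le C'
$$

uniformly in $n\in\mathbb Z$ and $t\in[0,1]$. Therefore $(u,\varphi)\mapsto\mathcal D(uW\varphi)$ is bounded from $\mathcal A\times Y$ to $C([0,1];X)$. It is bounded into $Y$, because (4) also gives $uW\varphi\in C([0,1];X_1)$.

The integral form of (1) is thus a smooth equation in $Y$. At $u=0$, its derivative in $\varphi$ is the identity plus a Volterra operator, and is invertible. The implicit function theorem applies. ∎

## 3. Exact steering of coherent field

### 3.1. Continuation from the wall

The following fact is of a standard type [14]. We include its short proof.

**Lemma 2.** *Let $J$ be an open interval, and let $\eta\in L^\infty(J;H^1)$ be odd and periodic in $x$, with $|i\eta_t+\eta_{xx}|\le C|\eta|$. Suppose that $\eta$ is a smooth function of $x$ with values in distributions on $J$, and that $\eta_x(0,\cdot)=0$. Then $\eta=0$.*

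*Proof.* Replace $\eta$ by zero for $x<0$. The inequality persists, since both Cauchy data vanish. Fix $[t_0-\delta,t_0+\delta]\subset J$ and put

$$
L=i\partial_t+\partial_x^2,\qquad \phi=\tfrac12(2\pi-x)^2-\tfrac12\Lambda(t-t_0)^2,\qquad \Lambda=3\pi^2/\delta^2 .
$$

The symmetric and antisymmetric parts of $e^{\tau\phi}Le^{-\tau\phi}$ are $L+\tau^2\phi_x^2$ and $-\tau(2\phi_x\partial_x+1+i\phi_t)$. Their commutator is $-4\tau\partial_x^2+4\tau^3\phi_x^2-\tau\Lambda$. Hence, for large $\tau$,

$$
\|e^{\tau\phi}Lv\|_{L^2}\ge\tau^{3/2}\|e^{\tau\phi}v\|_{L^2}
$$

for smooth $v$ compactly supported in $x<2\pi-1$. By mollification, it suffices that $v,Lv\in L^2$.

Take $v=\theta\eta$, where the cutoff $\theta$ is supported in $x<2\pi-1$, $t\in J$, and equals one for $x\le\pi$, $|t-t_0|\le\delta$. The function $[L,\theta]\eta$ belongs to $L^2$ and is supported where $\phi\le\pi^2/2$. Consequently,

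$$
(\tau^{3/2}-C)\,\|e^{\tau\phi}\theta\eta\|_{L^2}\le C'e^{\tau\pi^2/2}.
$$

Letting $\tau\to\infty$ shows that $\eta$ vanishes near $(0,\pi)\times\{t_0\}$. The point $t_0$ is arbitrary. ∎

### 3.2. Linear response

Let $\Psi(t)=\Phi_tf$, with $f\in\mathcal K$ and $g\in[0,G]$. The linear response to the pump solves

$$
i\xi_t=-\xi_{xx}+P\xi+Q\bar\xi+V\Psi,\qquad \xi(0)=0,\qquad P=U+2g|\Psi|^2,\quad Q=g\Psi^2 . \tag{5}
$$

By conservation of the norm, $\xi(1)$ lies in the tangent space

$$
\mathcal T=\Big\{\xi\in X:\ \mathrm{Re}\int_0^\pi\overline{\Psi(1)}\,\xi\,dx=0\Big\}.
$$

**Lemma 3.** *For all sufficiently large $\kappa$ and all $(g,f)\in[0,G]\times\mathcal K$, the map $u\mapsto\xi(1)$ sends $\mathcal A^2$ onto $\mathcal T$.*

*Proof.* Below, $C$ is independent of $g$, $f$, $k$, and large $\kappa$.

**Step 1. Duality.** Let $\gamma\ge0$ be the spatial mean of $P$, which is constant in time. In the sine basis, the homogeneous form of (5) is

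$$
i\dot\zeta_k=(k^2+\gamma)\zeta_k+\sum_l\left(A_{kl}\zeta_l+B_{kl}\bar\zeta_l\right). \tag{6}
$$

In terms of exponential Fourier coefficients,

$$
A_{kl}=\hat P_{k-l}-\hat P_{k+l}-\gamma\delta_{kl},\qquad B_{kl}=\hat Q_{k-l}-\hat Q_{k+l}.
$$

Both matrices are symmetric, and $A$ is real. Their entries and all their time derivatives decay faster than any power of $|k-l|$, uniformly in $(g,f)$. Also, $|A_{kk}|\le C/k$.

Introduce

$$
\mu_k=\frac{k}{(1+k^2/\kappa^2)^2},\qquad |\zeta|_\kappa=\sup_k\mu_k|\zeta_k| .
$$

For $\kappa\ge1$,

$$
\mu_k\ge\tfrac14k^{-3},\qquad \mu_k/\mu_l\le(1+|k-l|)^3 .
$$

So $A$ and $B$ are bounded in $|\cdot|_\kappa$ uniformly in $\kappa$, and (6) is uniquely solvable in this norm. For fixed $\kappa$, the weights $\mu_k$ are comparable to $k^{-3}$. Thus every bounded functional on $X$ has the form

$$
\sigma(\zeta,\xi)=\frac{\pi}{2}\,\mathrm{Im}\sum_k\bar\zeta_k\xi_k,\qquad |\zeta|_\kappa<\infty .
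$$

Let $\zeta(t)$ solve (6). In the time derivative of $\sigma(\zeta,\xi)$, the terms with $A$ and $B$ converge absolutely and cancel by symmetry. This leaves

$$
\sigma(\zeta(1),\xi(1))=-S_1(u_1)-S_2(u_2),
$$

where

$$
S_i(u)=\sum_k\int_0^1u\,\mathrm{Re}\big(\bar h_{ik}\zeta_k\big)\,dt,\qquad h_{ik}(t)=\int_0^\pi V_i\Psi\sin kx\,dx .
$$

Suppose the lemma fails along a sequence $\kappa\to\infty$, with corresponding parameters $(g,f)$. The adjoint of a nonsurjective operator is not bounded below. Adding a real multiple of $i\Psi(1)$ to $\zeta(1)$ does not change the functional on $\mathcal T$. Hence, for each member of the sequence, there is a solution of (6) with

$$
|\zeta(1)|_\kappa=1,\qquad \sigma(\Psi(1),\zeta(1))=0,\qquad \|S_1\|_{\mathcal A^*}+\|S_2\|_{\mathcal A^*}\le\kappa^{-7}. \tag{7}
$$

**Step 2. High modes.** Put $w_k=e^{i(k^2+\gamma)t}\zeta_k$. Gronwall's inequality gives $\mu_k(|w_k|+|\dot w_k|)\le C$.

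Apart from the term containing $A_{kk}$, the terms in the equation for $w_k$ oscillate with the frequencies $k^2-l^2$ ($l\ne k$) and $k^2+l^2+2\gamma$. All of these have modulus at least $k$. One integration by parts yields

$$
\mu_k|w_k(t)-w_k(1)|\le C/k . \tag{8}
$$

Next we compute $h_{1k}$. One has

$$
\int_0^\pi e^{-\kappa x}\sin lx\,\sin kx\,dx=\left[1-(-1)^{k+l}e^{-\pi\kappa}\right]\frac{2\kappa kl}{D_{kl}},
$$

where

$$
D_{kl}=(\kappa^2+k^2)^2+2l^2(\kappa^2-k^2)+l^4=\big(\kappa^2+(k-l)^2\big)\big(\kappa^2+(k+l)^2\big).
$$

Since $D_{kl}\ge\kappa^2(\kappa^2+k^2)$, the ratio $(\kappa^2+k^2)^2/D_{kl}$ differs from one by at most $3l^4/\kappa^2$. Summing against the rapidly decreasing coefficients $\Psi_l$, we get

$$
h_{1k}=2\kappa^{-3}\mu_k\,a_k,\qquad \|a_k-a\|_{C^1[0,1]}\le C\kappa^{-2},\qquad a(t)=\Psi_x(0,t). \tag{9}
$$

By Lemma 2, the function $a$ cannot vanish on an interval. Fix a nonzero $\chi_0\in C_c^\infty(0,1)$ with $\chi_0\ge0$. By compactness, $\int\chi_0|a_k|^2dt$ has a positive lower bound, uniform in $g$, $f$, $k$, and large $\kappa$.

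Extend $S_1$ to complex functions by linearity, and take $u=\chi_0a_ke^{i(k^2+\gamma)t}$. The norm of $u$ is at most $C$, because multiplication by $e^{ik^2t}$ only shifts Fourier coefficients. Then

$$
\kappa^3S_1(u)=\sum_l\mu_l\int_0^1\chi_0a_k\left[\bar a_l\,w_l\,e^{i(k^2-l^2)t}+a_l\,\bar w_l\,e^{i(k^2+l^2+2\gamma)t}\right]dt .
$$

By (8), the nonoscillating term equals $\mu_kw_k(1)\int\chi_0|a_k|^2dt+O(1/k)$. After one integration by parts, the other terms sum to at most

$$
C\sum_{l\ne k}\frac1{|k^2-l^2|}+C\sum_l\frac1{k^2+l^2}\le C\,\frac{\log(k+1)}{k}.
$$

Together with (7) and (8), this gives

$$
\mu_k|\zeta_k(t)|\le C\kappa^{-4}+C\,\frac{\log(k+1)}{k}\qquad(0\le t\le1). \tag{10}
$$

**Step 3. The limit.** Pass to a subsequence along which $(g,f)$ converges and each $\zeta_k$ converges uniformly in time. By (10), the supremum $|\zeta(1)|_\kappa=1$ is attained within a fixed finite set of indices. Since $\mu_k\to k$, the limit is nonzero.

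The bound $|\zeta_k|\le Ck^3$ and the decay of $A$ and $B$ allow passage to the limit in (6) and in the middle condition of (7). By (10), the limit satisfies $|\zeta_k|\le Ck^{-2}\log(k+1)$. Hence it belongs to $L^\infty((0,1);H^1)$.

For $F\in C_c^\infty(0,1)$, equation (6) gives

$$
(k^2+\gamma)\int F\zeta_k\,dt=-i\int\dot F\zeta_k\,dt-\sum_l\int F\,(A_{kl}\zeta_l+B_{kl}\bar\zeta_l)\,dt .
$$

Starting from $|\zeta_k|\le Ck^3$, induction yields

$$
\left|\int F\zeta_k\,dt\right|\le C_j\,k^{3-2j}\,\|F\|_{C^j}\qquad(j\ge0),
$$

uniformly along the sequence. Thus $\zeta$ and its limit are smooth functions of $x$ with values in distributions of time. Moreover, for real $\chi\in C_c^\infty(0,1)$, the functions

$$
R(x)=\int\chi\,\mathrm{Re}(\bar\Psi\zeta)\,dt
$$

converge in $C^\infty$.

**Step 4. The wall.** Each $R$ is even and vanishes at zero. So $R=R_2x^2+R_4x^4+O(x^6)$, uniformly along the sequence. Since $S_i(\chi)=\int_0^\pi V_iR\,dx$,

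$$
\kappa^3S_1(\chi)=2R_2+24R_4\kappa^{-2}+O(\kappa^{-4}),\qquad 8\kappa^3S_2(\chi)=2R_2+6R_4\kappa^{-2}+O(\kappa^{-4}).
$$

By (7), both left-hand sides are $O(\kappa^{-4})$. Hence $R_2$ and $R_4$ vanish in the limit, for every $\chi$.

From now on, $\Psi$ and $\zeta$ denote the limits. Put $b=\zeta_x(0,\cdot)$. The equations for $\Psi$ and $\zeta$ give

$$
\Psi=ax+\tfrac16\big(U(0)a-i\dot a\big)x^3+\dots,\qquad \zeta=bx+\tfrac16\big(U(0)b-i\dot b\big)x^3+\dots
$$

Therefore the vanishing of $R_2$ and $R_4$ means that

$$
\mathrm{Re}(\bar ab)=0,\qquad \mathrm{Im}(\bar a\dot b-\dot{\bar a}b)=0
$$

as distributions. On an interval $J$ where $a\ne0$, the first relation gives $b=i\vartheta a$ with real $\vartheta$. The second then reads $|a|^2\dot\vartheta=0$, so $\vartheta$ is constant.

The function $\eta=\zeta-i\vartheta\Psi$ solves (6), and $\eta_x(0,\cdot)=0$ on $J$. By Lemma 2 and uniqueness for (6), $\eta=0$ on $[0,1]$. The middle condition of (7) forces $\vartheta=0$. Thus $\zeta=0$, a contradiction. ∎

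### 3.3. Nonlinear response

*Proof of Theorem 1.* Fix a large $\kappa$ and a point $(g,f)\in[0,G]\times\mathcal K$. Near $\Phi_1f$, the orthogonal projection $\Pi$ onto $\mathcal T$ is a chart of the set of normalized states in $X$.

By Lemma 3, the derivative of $u\mapsto\Pi\varphi(1)$ at $u=0$ is onto. So each $y\in\mathcal T$ has a preimage of norm at most $K_0\|y\|$, for some $K_0$. By Lemma 1, this derivative changes by less than $1/(2K_0)$ in a neighborhood of $(g,f,0)$.

Successive correction of the residual, as in Graves' theorem [15], therefore converges geometrically. For all nearby $(g',f')$, it reaches any sufficiently close normalized target $f''$ with a control of norm at most $C\|f''-\Phi_1f'\|$. Lemma 1 gives a bound of the same form on the deviation of the whole trajectory.

Compactness makes the constants uniform. The controls vanish at the ends of each unit interval, so their concatenation is continuous. ∎

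## 4. Superposition of nonlinear modes

In this section $U=0$ and $g>0$ is arbitrary. At strong coupling, the linear expansion over modes used in [1] must be replaced by a nonlinear superposition.

The unpumped equation on the circle has global Birkhoff coordinates $(z_n)_{n\in\mathbb Z}$ [12]. The reflection $f(x)\mapsto-f(-x)$ acts on them as $z_n\mapsto-z_{-n}$ [13]. Odd functions are therefore parametrized by $c_m\propto z_m$, $m\ge1$. After rescaling, the results of [12] read as follows.

- **(B1)** For every integer $s\ge0$, the map $f\mapsto c$ is a real-analytic diffeomorphism from the odd functions of $H^s$ onto $h^s=\{c:\sum m^{2s}|c_m|^2<\infty\}$. It fixes zero, where its derivative is the sine transform up to constant factors.
- **(B2)** One has $\sum|c_m|^2=\int_0^\pi|f|^2dx$, and the coordinates of $e^{i\alpha}f$ are $e^{i\alpha}c$.
- **(B3)** The flow $\Phi_t$ acts as $c_m\mapsto e^{-i\omega_mt}c_m$. The real frequencies $\omega_m$ depend only on the numbers $n_l=|c_l|^2$.
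- **(B4)** Let $\Delta(\lambda,f)$ be the trace of the monodromy matrix of
$$
y_x=\begin{pmatrix}-i\lambda& iq\\-i\bar q&i\lambda\end{pmatrix}y,\qquad q=\sqrt{g/2}\,f .
$$
This entire function of $\lambda$ is conserved by $\Phi_t$ and determines all $n_m$.

The coordinate axes are exactly the nonlinear coherent modes. Indeed, if only $c_m$ is nonzero, (B2) and (B3) show that the state is stationary. It is then real up to a constant phase, with simple zeros. Their number does not change as $|c_m|\to0$, so by (B1) there are $m-1$ interior nodes.

The normalized stationary state $\varphi_m$ with $m-1$ nodes is unique up to a phase. To see this, note that its nodal intervals are congruent. On each of them it is the positive solution of prescribed norm, which is unique by strict convexity of the energy in the density.

The numbers $n_m$ are thus the mode populations. They sum to one at any coupling.

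## 5. Exact atom optics

### 5.1. Complete transfer

**Theorem 2.** *Let $U=0$, $g>0$, and let $f,f'\in\mathcal C$ be normalized. For every sufficiently large $\kappa$ there are $K,T_0$ such that, for every integer $T\ge T_0$, a pump (2) of amplitude at most $K/T$ transfers $f$ exactly to $f'$ in time $T$. In particular, this holds for the ground state $f=\varphi_1$ and any mode $f'=\varphi_m$.*

*Proof.* Let $c,c'$ be the coordinates of $f,f'$. Let $\mathcal K$ be the set of normalized states whose $m$th coordinate has modulus at most $\sqrt2(|c_m|+|c'_m|)$ for every $m$. By (B1), $\mathcal K$ is compact in $\mathcal C$. On its coordinate set, the inverse of the Birkhoff map is Lipschitz from $h^4$ to $X$.

For $0\le\tau\le1$, let $r(\tau)$ be the $\ell^2$-normalization of the sequence $(1-\tau)|c_m|+\tau|c'_m|$. This sequence has norm at least $1/\sqrt2$. So $r$ is a Lipschitz path in $h^4$ that stays in the coordinate set of $\mathcal K$.

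Define $f_j$ by its coordinates $r_m(j/T)\exp(i\alpha_m^{(j)})$, where

$$
\alpha_m^{(0)}=\arg c_m,\qquad \alpha_m^{(j+1)}=\alpha_m^{(j)}-\omega_m(f_j)+\delta_m . \tag{11}
$$

The argument of zero may be chosen arbitrarily. The frequencies do not depend on the phases. Hence one can choose $|\delta_m|\le\pi/T$ so that $\alpha_m^{(T)}=\arg c'_m$ modulo $2\pi$.

Then $f_0=f$, $f_T=f'$, and (B3) gives (3) with $\varepsilon=C/T$. Theorem 1 completes the proof. ∎

### 5.2. Minimal transfer time

The rate $1/T$ cannot be improved, even if the pump has arbitrary spatial structure.

**Theorem 3.** *Let $U=0$, $g>0$, and let the normalized states $f,f'$ have different populations. There is $b_0>0$ such that, for any real potential $V$ and any solution $\varphi\in C([0,T];H_0^1)$ of (1) going from $f$ to $f'$,*

$$
\int_0^T\|V(\cdot,t)\|_{L^\infty}\,dt\ge b_0 .
$$

*Proof.* Put

$$
d(f,f')=\sup_{\lambda\in\mathbb R}|\Delta(\lambda,f)-\Delta(\lambda,f')| .
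$$

By (B4), $d(f,f')>0$. For real $\lambda$, the diagonal part of the matrix in (B4) generates a unitary evolution. Variation of constants therefore gives

$$
d(f_1,f_2)\le L_g\|f_1-f_2\|_{L^2}
$$

for all normalized $f_1,f_2$, where $L_g$ depends only on $g$.

The function $\varphi$ and the unpumped solutions starting from its values are uniformly bounded, by conservation of the unpumped energy. Gronwall's inequality and (B4) then give

$$
d(\varphi(t),\varphi(t+h))=d(\Phi_h\varphi(t),\varphi(t+h))\le L_g\,e^{C_\varphi h}\int_t^{t+h}\|V\|_{L^\infty}\,ds .
$$

Sum over a partition of $[0,T]$ and let its mesh tend to zero. The constant $C_\varphi$ drops out, and the claim follows with $b_0=d(f,f')/L_g$. ∎

By Theorems 2 and 3, the minimal time for generating an excited mode with a small amplitude $\varepsilon$ lies between $b_0/\varepsilon$ and $K'/\varepsilon$, for a constant $K'$. The Rabi scaling of the transfer time thus holds at every strength of repulsion.

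### 5.3. Undamped Rabi oscillations

**Theorem 4.** *Let $U=0$, $g>0$, and $M\ge2$. For every sufficiently large $\kappa$ there are $K,\varepsilon_0>0$ with the following property. Let $r(\tau)$, $\tau\ge0$, be any path on the unit sphere of $\mathbb R^M$ with Lipschitz constant at most one. Let the normalized initial state have populations $n_m=r_m^2(0)$ for $m\le M$. For every $0<\varepsilon\le\varepsilon_0$, there is a pump (2) of amplitude at most $K\varepsilon$ such that, for all $t\ge0$,*

$$
|n_m(t)-r_m^2(\varepsilon t)|\le K\varepsilon\quad(m\le M),\qquad \sum_{m>M}n_m(t)\le K\varepsilon^2 .
$$

*At every integer time, both left-hand sides are exactly zero.*

*Proof.* Let $\mathcal K$ be the compact invariant set of normalized states with $c_m=0$ for $m>M$. Define $f_j$ by the coordinates $r_m(\varepsilon j)\exp(i\alpha_m^{(j)})$. The phases $\alpha_m^{(0)}$ are chosen to give the initial state, and the later ones follow the recursion (11) with $\delta_m=0$.

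The defect in (3) is at most $C\varepsilon$, so Theorem 1 applies to this infinite sequence. Between integer times, the solution stays within $C\varepsilon$ of $\Phi_{t-j}f_j$. The Birkhoff map is Lipschitz from $L^2$ to $\ell^2$ near $\mathcal K$, which gives both estimates. ∎

Take $r_1=\cos\tau$ and $r_m=\sin\tau$, with the other components zero. Then

$$
n_1(j)=\cos^2(\varepsilon j),\qquad n_m(j)=\sin^2(\varepsilon j)\qquad(j=0,1,2,\dots). \tag{12}
$$

These oscillations are complete and sinusoidal, and the leakage to other modes never accumulates. Any slow population history of the three-mode cascade, $\Lambda$, or $V$ type is obtained by another choice of $r$.

### 5.4. Mode unlocking in general traps

We now return to a general trap with weak interactions, which is the regime of [1]. Let $\lambda_k$ and $e_k$ be the Dirichlet eigenvalues and real normalized eigenfunctions of $H=-\partial_x^2+U$. For small $g$, let $\varphi_k$ be the nonlinear mode that continues $e_k$.

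Fix $m\ge2$, put $\nu=\lambda_m-\lambda_1$, and assume that there is no higher-order resonance with a third level:

$$
\lambda_1+j\nu\notin\operatorname{spec}H\qquad(j=2,3,\dots). \tag{13}
$$

**Theorem 5.** *Assume (13) and fix an integer $p\ge1$. For every sufficiently large $\kappa$ there are $K,g_0,T_0>0$ such that, for $0<g\le g_0$ and every integer $T\in[T_0,g^{-p}]$, a pump (2) of amplitude at most $K/T$ transfers $\varphi_1$ exactly to $\varphi_m$, up to a constant phase, in time $T$.*

*Proof.* For $c\in\mathbb C^2$, we construct a finite Lindstedt expansion

$$
F(c)=c_1e_1+c_2e_m+\sum_{1\le l<p}g^lF_l(c),
$$

together with real polynomials $\Omega_1=\lambda_1+O(g)$ and $\Omega_2=\lambda_m+O(g)$ in $g,|c_1|^2,|c_2|^2$, such that

$$
\sum_{i=1}^2\Omega_i\,(c_i\partial_{c_i}-\bar c_i\partial_{\bar c_i})F=HF+g|F|^2F+O(g^p). \tag{14}
$$

Each $F_l$ is a finite sum of monomials in $c,\bar c$ with real coefficient functions in $\mathcal C$. Under phase rotations of $c_1$ and $c_2$, these monomials have charges $(1-j,j)$, $j\in\mathbb Z$.

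At each order, the coefficient of such a monomial solves an equation with the operator $H-\lambda_1-j\nu$ and a real smooth right-hand side. For $j\ne0,1$, this operator is invertible, by (13) and because $\lambda_1$ is the lowest eigenvalue. For $j=0$, the monomial is $c_1$ times powers of $|c_1|^2$ and $|c_2|^2$. The component of the right-hand side along $e_1$ is then cancelled by a real correction to $\Omega_1$. For $j=1$, the same is done with $e_m$ and $\Omega_2$. This proves (14) by induction.

Gronwall's inequality in $X$ now gives, uniformly for $|c|\le2$ and small $g$,

$$
\Phi_1F(c)=F(e^{-i\Omega}c)+O(g^p). \tag{15}
$$

For $|c|=1$, the implicit function theorem provides a smooth factor $\rho(c,g)$ near one such that $f(c)=F(\rho c)$ is normalized. Write $\Omega(c)$ for the frequencies evaluated at $\rho c$. Conservation of the norm in (15) shows that $\rho(e^{-i\Omega(c)}c,g)=\rho(c,g)+O(g^p)$. Therefore

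$$
\Phi_1f(c)=f(e^{-i\Omega(c)}c)+O(g^p). \tag{16}
$$

The real functions $f(1,0)$ and $f(0,1)$ solve the stationary equation up to $O(g^p)$. The eigenvalues of $H$ are simple, so the implicit function theorem shows that they differ from $\varphi_1$ and $\varphi_m$ by $O(g^p)$ in every Sobolev norm.

Put

$$
c^{(j)}=\left(e^{i\alpha_1^{(j)}}\cos\frac{\pi j}{2T},\ e^{i\alpha_2^{(j)}}\sin\frac{\pi j}{2T}\right),\qquad \alpha^{(0)}=0,\quad \alpha^{(j+1)}=\alpha^{(j)}-\Omega(c^{(j)}).
$$

Take $f_j=f(c^{(j)})$, replacing the first and last terms by the exact modes with the corresponding phases. All these states lie in one compact subset of $\mathcal C$, independent of $T$ and of small $g$. By (16), the defect is at most $C(1/T+g^p)\le2C/T$. Theorem 1 applies. ∎

The monochromatic locking threshold of [1] is proportional to $g$. Theorem 5 gives complete transfer with an amplitude $O(g^p)$ for any $p$. There is no contradiction, since the pumps constructed here are not monochromatic.

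## 6. Conclusion

Two evanescent waves turn any approximate trajectory of a one-dimensional condensate, within a compact set of smooth states, into an exact one, at a cost proportional to the defect. In a box, this makes the condensate an exact finite-level atom at any strength of repulsion. Every nonlinear coherent mode can be generated by an arbitrarily weak pump, in a time of optimal order. Prescribed population oscillations can be maintained forever, with neither mode locking nor cumulative power broadening. In general nonresonant traps with weak interactions, exact transfer occurs far below the locking threshold.

The results are restricted to one dimension, and arbitrary coupling is treated only for the box. The admissible values of $\kappa$ and the constants $K$ come from compactness arguments and are not explicit. They depend on the trap, the coupling, and the states involved.
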